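\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\CP{\mathbb C\mathbb P}
\def\cL{\mathcal L}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[On the roots of Alexander polynomials]{On the Multiplicities of the Roots of Alexander Polynomials of Hurwitz Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the multiplicity of a root $\zeta\neq 1$ of the Alexander polynomial of a plane curve independently of the degree. If the points of the curve have multiplicity at most $m$, then the multiplicity of $\zeta$ is at most $5m+106$. This holds for all algebraic curves and for Hurwitz curves with simple or unibranch singularities. For algebraic curves we find the exact maximum when $m$ is large and the order of $\zeta$ is not six. For a curve with only nodes and cusps, the exponent of $t^2-t+1$ is at most $22$ in the Hurwitz case and at most $12$ in the algebraic case.
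\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Hurwitz curves, which go back to Moishezon \cite{Mo}, are the symplectic counterparts of plane algebraic curves. We use the definition of \cite{GK}. Thus a Hurwitz curve $\bar H\subset\CP^2$ of degree $d$ is a real surface on which a linear projection restricts to a positive branched covering of degree $d$, and which is complex analytic near the finitely many critical points. Every reduced algebraic curve is a Hurwitz curve. After a rescaling of the fibres of the projection, every Hurwitz curve is symplectic.

Let $L_\infty$ be a generic fibre. The total linking number defines an infinite cyclic covering of $\CP^2\setminus(\bar H\cup L_\infty)$. The {\it Alexander polynomial} $\Delta(t)$ is the characteristic polynomial of the deck transformation on the first complex homology of this covering. We write $s(\zeta)$ for the multiplicity of $\zeta$ as a root of $\Delta(t)$.

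Greuel and Kulikov \cite{GK} proved that the roots of $\Delta(t)$ are $d$-th roots of unity, that $\Delta(t)$ divides $(t-1)(t^d-1)^{d-2}$, and that $s(1)+1$ is the number of components of $\bar H$. In particular,
\begin{equation}\label{old}
s(\zeta)\leq d-2\qquad\text{for }\zeta\neq1 .
\end{equation}
For algebraic curves this is due to Libgober \cite{Lib}; for symplectic curves see also \cite{AG}. Kulikov \cite{Ku} showed that every product $P(t)$ of cyclotomic polynomials with $P(1)=1$ comes from an irreducible Hurwitz curve. So a bound which does not involve $d$ must involve the singularities.

The most studied case is that of algebraic curves with only nodes and ordinary cusps. Here the only root other than $1$ is, up to conjugation, $\zeta=e^{2\pi i/6}$. Cogolludo-Agust\'{\i}n and Libgober \cite{CL} proved that $s(\zeta)\leq\frac56d-1$ and gave an example with $s(\zeta)=4$. Kloosterman \cite{Kl} lowered the bound to about $0.445\,d$. To our knowledge it has remained open whether $s(\zeta)$ is bounded for these curves. For line arrangements, see \cite{CDO} for bounds on $s(\zeta)$ and \cite{XYZ} for recent restrictions on $\zeta$. Papadima and Suciu \cite{PS} proved that $s(\zeta)\leq2$ for arrangements with only double and triple points.

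Our aim is to replace $d$ in (\ref{old}) by the largest multiplicity of a point of $\bar H$. Let $\overline X_d$ be a resolution of the $d$-sheeted cyclic covering of $\CP^2$ branched along $\bar H$, and let $\omega$ be the pull-back to $\overline X_d$ of the class of a line. By \cite[Theorem 0.4]{GK}, whose proof is equivariant, the $\zeta$-eigenspace of the deck transformation in $H^1(\overline X_d,\mathbb C)$ has dimension $s(\zeta)$ for $\zeta\ne1$. Denote by $r(\zeta)\leq s(\zeta)$ the rank of the Hermitian form $i\,\alpha\cup\bar\beta\cup\omega$ on this eigenspace.

For $n>1$, let $\theta_n$ be the largest fraction $a/n\leq 1/2$ with $a$ prime to $n$. We have $\theta_6=1/6$, $\theta_n\geq1/4$ for $n\neq6$, and $\theta_n\geq\frac12-\frac2n$.

In the following statements $m\geq2$, all points of the curve have multiplicity at most $m$, and $\zeta$ is a root of unity of order $n>1$.

\begin{thm}\label{main}
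Let $\bar H$ be a Hurwitz curve of any degree. Then
\begin{itemize}
\item[($i$)] $\displaystyle r(\zeta)+1<\frac{1-\theta_n}{\theta_n}\,m+\frac3{\theta_n^2}\leq 5m+108$;
\item[($ii$)] $s(\zeta)=r(\zeta)$ if $\bar H$ is algebraic, and also if each singular point of $\bar H$ is simple {\rm(}of type $A$, $D$ or $E${\rm)} or unibranch.
\end{itemize}
In both cases of {\rm(}$ii${\rm)} we therefore have $s(\zeta)\leq5m+106$.
\end{thm}

Put $m^*=m-2$ if $n$ divides $m$, and $m^*=m-1$ otherwise. There are algebraic curves of arbitrarily large degree with $s(\zeta)\geq m^*$ (see section \ref{alg}), so the linear growth in $m$ cannot be improved. For algebraic curves these examples turn out to be extremal.

\begin{thm}\label{sharp}
There is an absolute constant $C$ such that for every reduced plane algebraic curve
$$s(\zeta)\leq\max(m^*,C)\ \text{ if } n\neq6,\qquad s(\zeta)\leq\max(2m,C)\ \text{ if } n=6 .$$
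In particular, for $n\neq6$ and $m\geq C+2$ the largest possible value of $s(\zeta)$ is exactly $m^*$.
\end{thm}

\begin{thm}\label{cusp}
Let $\bar H$ be a Hurwitz curve of degree $d$ with $c$ components, whose singular points are nodes and $\kappa$ ordinary cusps. Then $\Delta(t)=\pm(t-1)^{c-1}(t^2-t+1)^s$, where
\begin{itemize}
\item[($i$)] $\displaystyle\kappa\geq\frac{s}{s+1}\cdot\frac{d^2}3$;
\item[($ii$)] $s\leq22$;
\item[($iii$)] $s\leq12$ if $\bar H$ is algebraic.
\end{itemize}
\end{thm}

Equality holds in ($i$) for the sextics with $6$, $8$ and $9$ cusps which have $s=1,2,3$. An inequality of this shape was expected by Kloosterman \cite[Introduction]{Kl}.

By \cite[Theorem 0.4]{GK}, by \cite{CL} and by \cite[Section 3]{Kl}, Theorem \ref{cusp} has the following consequences.

\begin{cor}
A resolution of a cyclic covering of $\CP^2$ of any degree, branched along a Hurwitz curve with only nodes and cusps and possibly along $L_\infty$, has $b_1\leq44$.
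\end{cor}

\begin{cor}
Let $F(u,v)=0$ define a reduced projective curve of degree $6k$ with only nodes and cusps. Then the Mordell--Weil rank of $y^2=x^3+F(u,v)$ over $\mathbb C(u,v)$ is at most $24$.
\end{cor}

The proofs compare two estimates. The relation $\alpha\cup\alpha=0$, averaged over an eigenspace, shows that a curve with large $r(\zeta)$ has many singular points. The averaging is the one which gives Welch's bound \cite{We} for systems of vectors. The resulting inequality can be compared with Nori's theorem \cite{No} that curves with few singular points have abelian groups. In the other direction we use Pl\"ucker's formula, Varchenko's semicontinuity of the spectrum \cite{Va} in the topological form of Borodzik and N\'emethi \cite{BN}, and, for algebraic curves, Langer's inequality \cite{La}. Holomorphic $1$-forms on cyclic coverings and their relation to pencils were studied earlier in \cite{ACL}.

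For non-algebraic curves, Theorem \ref{main}($ii$), and with it Theorem \ref{cusp}, uses the recent solution of the symplectic isotopy problem for smooth curves (see Proposition \ref{nondeg}). Theorem \ref{main}($i$) and all statements on algebraic curves are independent of it. We do not bound $s(\zeta)-r(\zeta)$ for Hurwitz curves with arbitrary singularities, and we do not know whether the bounds $2m$, $22$ and $12$ are optimal.

Sections \ref{res} and \ref{forms} contain the two estimates, and section \ref{loc} compares them at a singular point. Theorems \ref{main} and \ref{cusp} are proved in section \ref{hur}, and Theorem \ref{sharp} in section \ref{alg}.

\section{Numerical invariants of singular points}\label{res}

Let $Y\to\CP^2$ be the minimal sequence of blow-ups after which the proper transform $\bar H'$ of $\bar H$ is smooth and the total transform has normal crossings. We use the standard language of infinitely near points (see \cite{Ca}). The letters $q,i,j$ denote centres of these blow-ups, and $p$ denotes a singular point of $\bar H$. We write $j\geq q$ if $j$ is equal or infinitely near to $q$, and $j\to q$ if $j$ is proximate to $q$.

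For each $q$ we denote by
\begin{itemize}
\item $m_q$ the multiplicity at $q$ of the proper transform of $\bar H$;
\item $e_q$ the number of points to which $q$ is proximate, so that $e_p=0$, $e_q=1$ for {\it free} points $q\ne p$, and $e_q=2$ for {\it satellite} points;
\item $E_q$ and $E_q^*$ the proper and total transforms in $Y$ of the exceptional curve of $q$;
\item $N_q$ the multiplicity of $E_q$ in the total transform of $\bar H$;
\item $\nu_q$ the {\it valence} of $q$, that is, the number of points in which $E_q$ meets the rest of the total transform.
\end{itemize}
We have
$$N_q=m_q+\sum_{q\to i}N_i,\qquad m_q=\bar H'\cdot E_q+\sum_{j\to q}m_j,$$
and $\nu_q=e_q+\bar H'\cdot E_q+\#\{j\to q: j\text{ free}\}$. Putting $\Omega_q=m_q+e_q-2$, we get
\begin{equation}\label{val}
\nu_q-2=\Omega_q-\sum_{j\to q}\Omega_j .
\end{equation}
Let $\mathrm{Sat}_q$ be the set of satellite points which are proximate to two points $\geq q$. Summing (\ref{val}) gives
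\begin{equation}\label{sumval}
\sum_{j\geq q}(\nu_j-2)=\Omega_q-\sum_{j\in\mathrm{Sat}_q}m_j .
\end{equation}

Call $q$ an {\it end} if $\nu_q=1$. An end $q\neq p$ is free and has exactly one immediate successor $q^+$, which is a satellite point. If $m_{q^+}<m_q$, then $q^+$ has an immediate successor proximate to $q$; it is again a satellite point.

Put $w_q=m_q^2$ if $q$ is a satellite point, and $w_q=m_q(m_q-1)$ otherwise. By (\ref{sumval}), the number of branches at $p$ is $m_p-\sum_{\mathrm{Sat}_p}m_j$. So Milnor's formula for the Milnor number $\mu_p$ gives
$$P(p):=\sum_{q\geq p}w_q=\mu_p+m_p-1 .$$

Fix $\theta\in(0,1)$ with $\theta d\in\mathbb Z$. Let $v_q$ be the fractional part of $\theta N_q$, and put
$$k_q=\lfloor\theta N_q\rfloor-\sum_{q\to i}\lfloor\theta N_i\rfloor,\qquad y_q=k_q-\theta m_q=\sum_{q\to i}v_i-v_q .$$
Then $k_q=\lfloor\theta m_q+\sum_{q\to i}v_i\rfloor$. Hence $0\leq k_q\leq m_q+e_q-1$ and $-1<y_q\leq e_q$. Finally, put
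$$S(p)=\sum_{q\geq p}\Big(\binom{m_q}2+k_q(m_q+e_q-1-k_q)\Big).$$

\begin{prop}\label{upper}
For every Hurwitz curve of degree $d$,
$$\sum_pP(p)\leq d(d-1),\qquad \sum_pS(p)\leq\big(\tfrac12+\theta-\theta^2\big)d^2-\big(\tfrac12+\theta\big)d .$$
\end{prop}

\begin{proof}
The braid monodromy of $\bar H$ is a factorization of the full twist, whose exponent sum is $d(d-1)$. A critical point $p$ contributes $\mu_p+I_p-1$, where $I_p\geq m_p$ is the local intersection number of $\bar H$ with the fibre. This proves the first inequality.

Choose $a$ slightly larger than $\theta$ with $e^{2\pi ia}$ transcendental. The spectrum of $(\bar H,p)$ consists of $\mu_p$ numbers in $(0,2)$ and is symmetric about $1$. We claim that exactly $S(p)$ of them lie in $(a,a+1)$.

The number of those below $a$ is the colength of the multiplier ideal of the germ with exponent $a$ (see \cite{Bu}). Locally over $p$ this ideal is the direct image of $\mathcal O_Y(-\sum(k_q-1)E_q^*)$, and the higher direct image vanishes \cite[Theorem 9.4.1]{Laz}. By Riemann--Roch the colength is $\sum\binom{k_q}2$. Replacing $a$ by $1-a$ replaces $k_q$ by $k_q'=m_q+e_q-1-k_q$. So the number in question is
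$$\mu_p-\sum_{q\geq p}\Big(\binom{k_q}2+\binom{k'_q}2\Big)=\mu_p-\sum_{q\geq p}\binom{m_q+e_q-1}2+\sum_{q\geq p}k_qk_q'=S(p).$$
Hence, with a suitable sign convention, $S(p)$ is the positive index of the Tristram--Levine form of the link of $p$ at $e^{2\pi ia}$ (see \cite{BN}).

Replace $\bar H$ near its singular points by Milnor fibres. This gives a smooth symplectic curve of degree $d$. Its part $F$ in a large ball $B$ is connected, has $b_1(F)=(d-1)^2$, and is bounded by the link of an ordinary $d$-fold point.

Consider the intersection form on $H_2(B\setminus F)$ with coefficients twisted by $e^{2\pi ia}$. It is non-degenerate of rank $b_1(F)$, and its signature is the Tristram--Levine signature of $\partial F$ (see \cite{Vi}). The same holds for each Milnor fibre in its Milnor ball, and these balls give mutually orthogonal non-degenerate subspaces. Comparing positive indices, we find that $\sum S(p)$ is at most the value of $S$ at an ordinary $d$-fold point. This value is $\binom d2+\theta d(d-1-\theta d)$.
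\end{proof}

\section{Hermitian forms on the cohomology of cyclic coverings}\label{forms}

Let $f:X\to Y$ be the normalized $d$-sheeted cyclic covering branched along the total transform of $\bar H$. It has only cyclic quotient singularities, so $H^1(X,\mathbb C)=H^1(\overline X_d,\mathbb C)$.

Let $\cL\subset f_*\mathbb C$ be the eigensheaf of the deck transformation for $\zeta=e^{2\pi i\theta}$. We choose the deck transformation so that the $\theta$-th power of a local equation of $\bar H$ has this eigenvalue. The sheaf $\cL$ vanishes on $\bar H'$ and on the curves $E_q$ with $v_q\neq0$; we call these curves {\it non-trivial}. Elsewhere it is a unitary local system of rank one. Put $V=H^1(Y,\cL)\subset H^1(X,\mathbb C)$, so that $\dim V=s(\zeta)$.

For $\alpha,\beta\in V$ the class $i\,\alpha\cup\bar\beta$ is invariant, so it equals $f^*B(\alpha,\beta)$ for a unique $B(\alpha,\beta)\in H^2(Y,\mathbb C)$. Let $L$ be the class of a line. Define Hermitian forms on $V$ by
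$$h=B\cdot L,\qquad g_q=B\cdot E_q^*,\qquad\text{so that}\qquad B=hL-\sum_qg_qE_q^* .$$
The rank of $h$ is $r(\zeta)$. We write $h(\alpha)$ for $h(\alpha,\alpha)$, and similarly for $g_q$. Let $\rho_q$ be the positive index of $g_q$.

We have $B(\alpha,\alpha)^2=0$ because $\alpha\cup\alpha=0$. We have $B\cdot\bar H'=0$ because $\cL$ vanishes on $\bar H'$. That is,
\begin{equation}\label{two}
h(\alpha)^2=\sum_qg_q(\alpha)^2,\qquad d\,h=\sum_qm_qg_q .
\end{equation}

\begin{prop}\label{welch}
Put $\displaystyle\Lambda(p)=\sum_{q\geq p}\frac{\rho_q}{\rho_q+1}\,m_q^2$. If $h$ has positive index $r$, then
$$\frac r{r+1}\,d^2\leq\sum_p\Lambda(p).$$
\end{prop}

\begin{proof}
Restrict all forms to an $r$-dimensional subspace on which $h$ is positive definite. Regard them as Hermitian operators, with $h$ the identity, and put $\gamma_q=\operatorname{tr}g_q$. For a standard complex Gaussian vector $\alpha$, the mean of $g(\alpha)^2$ is $(\operatorname{tr}g)^2+\operatorname{tr}g^2$. Thus (\ref{two}) gives
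$$r^2+r=\sum_q(\gamma_q^2+\operatorname{tr}g_q^2),\qquad dr=\sum_qm_q\gamma_q .$$
If $\gamma_q>0$, then $\rho_q>0$ and $\operatorname{tr}g_q^2\geq\gamma_q^2/\rho_q$. By the Cauchy--Schwarz inequality,
$$d^2r^2\leq\Big(\sum_{\gamma_q>0}m_q\gamma_q\Big)^2\leq\sum_p\Lambda(p)\cdot\sum_{\gamma_q>0}\frac{\rho_q+1}{\rho_q}\gamma_q^2\leq(r^2+r)\sum_p\Lambda(p).\qedhere$$
\end{proof}

To estimate $\rho_q$ we use the following fact (see \cite[\S2]{DM}). Take a rank one local system on a sphere with $l>0$ punctures and monodromies $e^{2\pi iu_1},\dots,e^{2\pi iu_l}$, where $0<u_j<1$, and extend it by zero. Then its $H^1$ has dimension $l-2$. The form $i\,\alpha\cup\bar\beta$ on $H^1$ is non-degenerate, with positive index $\sum(1-u_j)-1$.

Put $b_j=\dim H^1(E_j,\cL)$ and $R_q=\sum_{j\geq q}b_j$. If $v_j\neq0$, then $b_j=0$. If $v_j=0$ and $E_j$ meets non-trivial curves in $l$ points, then $l\neq1$ and $b_j=\max(l-2,0)$.

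\begin{lem}\label{rank}
For every $q$ the following hold.
\begin{itemize}
\item[($i$)] $\rho_q\leq m_q+e_q-1-k_q$.
\item[($ii$)] $\rho_q\leq\operatorname{rank}g_q\leq R_q$.
\item[($iii$)] $R_q\leq\Omega_q$ if $q$ is not an end, and $R_q\leq\Omega_q+1$ if it is. In the case of equality, each point of $\mathrm{Sat}_q$ is of the form $j^+$ for an end $j$, and $b_j=\nu_j-2$ for all $j\geq q$ which are not ends.
\item[($iv$)] $R_q\leq m^*$.
\end{itemize}
\end{lem}

\begin{proof}
($i$) On the surface containing $q$, take a small disc through $q$ in a generic direction, and a nearby parallel disc missing $q$. Join their boundaries by a thin annulus. Lift this configuration to $Y$, reversing the orientation of the first disc. We obtain a sphere in the class $E_q^*$.

This sphere meets $\bar H'$ positively in $m_q$ points, each $E_i$ with $q\to i$ positively once, and $E_q$ negatively once. The form $g_q$ is pulled back from it. Therefore
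$$\rho_q\leq(1-\theta)m_q+\sum_{q\to i}(1-v_i)+v_q-1=m_q+e_q-1-k_q .$$

($ii$) The class $E_q^*$ is a combination of the $E_j$ with $j\geq q$, and the form $B\cdot E_j$ has rank at most $b_j$.

($iii$) We have $b_j\leq\nu_j-2$, except that $b_j=\nu_j-1$ for an end. The map $j\mapsto j^+$ embeds the set of ends $j>q$ into $\mathrm{Sat}_q$. Now apply (\ref{sumval}).

($iv$) If $q\geq p$, then $R_q\leq R_p\leq m_p-1$. It remains to exclude $R_p=m_p-1$ when $n$ divides $m_p$. In that case $p$ is an end and $v_p=0$. Follow the chain of curves of valence two which starts at $E_p$. No curve with $v_j=0$ meets non-trivial curves in exactly one point, so $v_j=0$ along the whole chain. Hence the chain does not reach $\bar H'$, and it arrives at a curve $E_j$ with $\nu_j\geq3$ and $b_j\leq\nu_j-3$. This contradicts ($iii$).
\end{proof}

\begin{lem}\label{propor}
If all the forms $g_q$ are multiples of $h$, then $r(\zeta)\leq m^*$. This is the case whenever $h$ is indefinite.
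\end{lem}

\begin{proof}
If $h\neq0$, then some $g_q\ne0$ by (\ref{two}). So the first claim follows from Lemma \ref{rank}.

By (\ref{two}), each $g_q$ vanishes on the isotropic cone of $h$. Suppose that $h$ is indefinite, and split $V$ orthogonally into a positive part, a negative part and the radical. Take $x,y,z$ in these three summands with $h(x)=-h(y)=1$. Then $g_q(x+uy+z)=0$ for all $u$ with $|u|=1$. Varying $u$ and $z$, we see that $g_q(x)=-g_q(y)$, that $g_q(x,y)=0$, and that $z$ lies in the radical of $g_q$. Thus $g_q$ is a multiple of $h$.
\end{proof}

The cup product is defined over $\mathbb Q$, so $r(\zeta)$ and $s(\zeta)$ depend only on the order $n$ of $\zeta$. Complex conjugation replaces $\theta$ by $1-\theta$ and changes the sign of $h$. Together with Lemma \ref{propor} this gives the following reduction.

\begin{cor}\label{choice}
Either $r(\zeta)\leq m^*$, or for some $\theta\in\{\theta_n,1-\theta_n\}$ the form $h$ is positive semidefinite of rank $r(\zeta)$.
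\end{cor}

\begin{prop}\label{nondeg}
The form $h$ is non-degenerate if $\bar H$ is algebraic, and also if each singular point of $\bar H$ is simple or unibranch.
\end{prop}

\begin{proof}
In the algebraic case $V=V^{1,0}\oplus V^{0,1}$. The summands are orthogonal, and $h$ is positive definite on the first and negative definite on the second.

In the other case all valences are at most three, and over a simple point exactly one valence, or none, equals three. Let $\alpha$ lie in the radical of $h$. By (\ref{two}), $B(\alpha,\alpha)=0$. Each $H^1(E_j,\cL)$ has dimension at most one and carries a non-degenerate form. Hence $\alpha$ vanishes on each $E_j$.

We show that $\alpha$ vanishes on the whole exceptional tree over a point $p$. By the Mayer--Vietoris sequence, it suffices to show that $\bigoplus H^0(E_j,\cL)\to\bigoplus\cL_x$ is onto, where $x$ runs over the double points of the tree. Let $\Gamma$ be a maximal subtree of curves with $v_j=0$. Call a curve of $\Gamma$ {\it outer} if it meets a non-trivial curve. For the other curves of $\Gamma$ we have $H^0(E_j,\cL)=\mathbb C$. So the map is onto provided that each $\Gamma$ has at most one outer curve.

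Suppose that $\Gamma$ has two outer curves. Each of them meets non-trivial curves twice, so both have valence three. Thus $p$ is not simple, and hence it is unibranch. An edge of $\Gamma$ between the two curves defines a torus in the Milnor sphere, on which $\cL$ is trivial. One side of the torus is disjoint from the link. The first homology of this side is generated by that of the torus, since the ambient manifold is $S^3$. Therefore $v_j=0$ for all curves on this side. This is impossible, since one of them is outer.

So $\alpha$ vanishes over each Milnor ball. Let $\bar H_0$ be the smooth symplectic curve obtained by inserting Milnor fibres. By the Mayer--Vietoris sequence, the restriction of $\alpha$ to the complement $W$ of $\bar H$ and of the Milnor balls extends to a twisted class on $\CP^2\setminus\bar H_0$.

Every smooth symplectic curve in $\CP^2$ is isotopic to an algebraic one. This is the smooth case of \cite[Theorem 7.1]{LLS}; as explained there, it is due to Siebert and Tian for $d\leq17$ and was first proved in all degrees by Gu. Hence $\pi_1(\CP^2\setminus\bar H_0)$ is finite, and $\alpha$ vanishes on $W$. But $W$ is a deformation retract of $\CP^2\setminus\bar H$. Moreover, $H^1(X,\mathbb C)$ embeds into the cohomology of the complement of the branch curves in $X$. Thus $\alpha=0$.
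\end{proof}

\section{A local inequality}\label{loc}

Fix a singular point $p$. For $q\geq p$ put
$$G_q=w_q-\frac{\rho_q}{\rho_q+1}\,m_q^2,\qquad\text{so that}\qquad\sum_{q\geq p}G_q=P(p)-\Lambda(p).$$
Put also $D_q=k_q(k_q-1)$ for $q\neq p$, and $D_p=k_p^2+m_p-1-\rho_p$.

\begin{lem}\label{defect}
We have $(\frac12+\theta)P(p)-S(p)\leq\sum_{q\geq p}D_q$.
\end{lem}

\begin{proof}
Substitute $\theta m_q=k_q-y_q$. The contribution of $q$ to the left hand side becomes
$$\begin{array}{ll}
-\Omega_qy_q+k_q^2+v_q&\text{if }q=p,\\
-\Omega_qy_q+k_q(k_q-1)&\text{if $q$ is free},\\
-\Omega_qy_q+k_q(k_q-1)+m_q/2\quad&\text{if $q$ is a satellite point}.
\end{array}$$
By (\ref{val}), $-\sum\Omega_qy_q=\sum v_q(\nu_q-2)$. Since $\rho_p\leq R_p$, it suffices to prove that
$$v_p+\sum_qv_q(\nu_q-2)+\frac12\sum_{j\in\mathrm{Sat}_p}m_j\leq m_p-1-R_p .$$
Put $a_q=(1-v_q)(\nu_q-2)-b_q$. By (\ref{sumval}), the last inequality is equivalent to
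\begin{equation}\label{need}
(1-v_p)+\sum_qa_q+\frac12\sum_{j\in\mathrm{Sat}_p}m_j\geq0 .
\end{equation}

If $q$ is not an end, then $a_q\geq0$, because $b_q=0$ when $v_q\neq0$. For an end, $a_q=v_q-1\geq-1$. If $p$ is an end, then $a_p$ cancels the first term of (\ref{need}).

Let $q\neq p$ be an end, and put $j=q^+$. We compensate $a_q$ by terms belonging to $j$ and to the satellite immediate successors of $j$. Different ends use different terms. There are three cases.

If $m_j\geq2$, then $m_j/2\geq1$ suffices. If $m_j=1$ and $j$ has a satellite immediate successor, then these two points together contribute at least $1$.

In the remaining case $m_q=m_j=1$ and $\nu_j=3$. Moreover $N_j=2N_q$, so $v_j$ is the fractional part of $2v_q$. We have
$$a_q+a_j+\tfrac12m_j=v_q+\tfrac12-v_j-b_j .$$
If $b_j=0$, this is non-negative. If $b_j=1$, then $v_j=0$ and the neighbour $E_q$ of $E_j$ is non-trivial. So $v_q=\frac12$, and the expression is zero.
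\end{proof}

Call $\{q,q^+\}$ a {\it special pair} if $q$ is a free point with $\rho_q\geq m_q$. By Lemma \ref{rank}, such a point is an end, and $\rho_q=R_q=m_q$. Different special pairs are disjoint.

\begin{lem}\label{gain}
For a special pair, $D_q=D_{q^+}=0$ and $G_q+G_{q^+}\geq0$. For every point $q$ which is not in a special pair,
$$G_q\geq0\qquad\text{and}\qquad D_q\leq\big(\theta(1-\theta)m_q+3\big)G_q .$$
\end{lem}

\begin{proof}
Let $\{q,q^+\}$ be special. Then $m_{q^+}=m_q$. Indeed, otherwise $q^+$ would have an immediate successor in $\mathrm{Sat}_q$, contrary to the equality case of Lemma \ref{rank}($iii$). Since $\rho_{q^+}\leq m_q$, we get
$$G_q+G_{q^+}\geq-\frac{m_q}{m_q+1}+\frac{m_q^2}{m_q+1}\geq0 .$$
By Lemma \ref{rank}($i$), $k_q=0$. Thus $v_q=\theta m_q+v_i$, where $q\to i$. Hence $k_{q^+}=\lfloor2v_q\rfloor\leq1$, and $D_q=D_{q^+}=0$.

Now let $q$ be any other point, and drop the index $q$ until the end of the proof. Put $y'=e-y\in[0,e+1)$ and
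$$\varphi=\frac{k(m+e-k)}m=\theta(1-\theta)m+\theta y'+(1-\theta)y+\frac{yy'}m .$$
If $y\geq0$, the sum of the last three terms is at most $e+e^2/4\leq e+1$. If $y<0$, it is less than $e+1$. So $\varphi\leq\theta(1-\theta)m+e+1$. We also have $\rho+1\leq m+e-k$ by Lemma \ref{rank}($i$).

If $e=0$, then $G=m(m-1-\rho)/(\rho+1)$. This is at least $m-1-\rho\geq0$, and at least $mk/(m-k)$. Hence $D\leq(\varphi+1)G$.

If $e=1$, then $G$ is given by the same formula. It is non-negative because $\rho\leq m-1$, and it is at least $m(k-1)/(m+1-k)$. Hence $D\leq\varphi G$.

If $e=2$, then $G=m^2/(\rho+1)\geq m(k-1)/(m+2-k)$, because $k-1\leq m$. Again $D\leq\varphi G$.
\end{proof}

\section{Bounds for Hurwitz curves}\label{hur}

\begin{proof}[Proof of Theorem \ref{main}]
Part ($ii$) is Proposition \ref{nondeg}. For ($i$) we may assume that $n$ divides $d$ and that $r=r(\zeta)>m^*$. Choose $\theta$ as in Corollary \ref{choice}, and put $K=\theta(1-\theta)m+3$. Lemmas \ref{defect} and \ref{gain} give
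$$(\tfrac12+\theta)P(p)-S(p)\leq K\big(P(p)-\Lambda(p)\big),$$
that is,
$$K\Lambda(p)\leq(K-\tfrac12-\theta)P(p)+S(p).$$
Sum over $p$ and apply Propositions \ref{upper} and \ref{welch}. We obtain
$$K\frac r{r+1}d^2\leq(K-\theta^2)d^2-Kd .$$
Hence $r+1<K/\theta^2=\frac{1-\theta}\theta m+\frac3{\theta^2}$. The last expression decreases with $\theta$, and $\theta\geq\theta_n\geq1/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
By Proposition \ref{nondeg}, $s(\zeta)=r(\zeta)$. The form $h$ is definite. Indeed, otherwise its rank would be at least $2$, and at most $m^*\leq1$ by Lemma \ref{propor}. So we may assume that $h$ is positive definite.

At a node $R_p=0$. At a cusp the numbers $m_q$ are $2,1,1$ and the numbers $N_q$ are $2,3,6$. So $R_p=1$ if $n=6$, and $R_p=0$ otherwise. By Proposition \ref{welch}, $s(\zeta)=0$ for $n\neq6$. For $n=6$ we have $\Lambda(p)\leq(4+1+1)/2=3$ at each cusp. This gives the form of $\Delta(t)$ and proves ($i$).

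If $s>0$, then $6$ divides $d$. For $\theta=1/6$, a cusp has $S(p)=2$ and a node has $S(p)=1$. Proposition \ref{upper} gives $2\kappa<\frac{23}{36}d^2$. By ($i$), $\frac s{s+1}<\frac{23}{24}$, which proves ($ii$).

Langer \cite[(11.2.1)]{La} proved that for algebraic curves with simple singularities
$$\limsup_{d\to\infty}\frac\kappa{d^2}\leq\frac{125+\sqrt{73}}{432}<\frac{13}{42}.$$
Pull $\bar H$ back by a generic endomorphism of $\CP^2$ given by forms of degree $k$. The result is a curve of degree $kd$ with $k^2\kappa$ cusps and otherwise only nodes. Letting $k\to\infty$, we see that $\kappa/d^2<13/42$ for $\bar H$ itself. By ($i$), $\frac s{s+1}<\frac{13}{14}$, which proves ($iii$).
\end{proof}

For ordinary singular points, and so for line arrangements, the constants are better.

\begin{prop}\label{ord}
If all singular points of $\bar H$ are ordinary and $n>2$, then
$$r(\zeta)+1<\frac{1-\theta_n}{\theta_n}(m-1).$$
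\end{prop}

\begin{proof}
Here $R_p\leq m-2$. This settles the case when $h$ is indefinite, by the proof of Lemma \ref{propor}. Otherwise choose $\theta\geq\theta_n$ so that $h\geq0$. Then $\rho_p=0$ unless $n$ divides $m_p$, and in that case $\rho_p+1\leq(1-\theta_n)m_p$. Thus
$$\Lambda(p)\leq\Big(1-\frac{\theta_n}{(1-\theta_n)(m-1)}\Big)P(p),$$
and Propositions \ref{upper} and \ref{welch} apply.
\end{proof}

For $m=n=3$ we get $s(\zeta)\leq2$, since ordinary triple points are simple. This extends the bound of \cite{PS} from line arrangements to all Hurwitz curves with ordinary double and triple points.

\section{The exact bound for algebraic curves}\label{alg}

We begin with the examples. Let $A$ be a generic form whose degree $k$ is divisible by $n$, let $\ell$ be a linear form, and let $c_1,\dots,c_m$ be generic constants. All singular points of the curve $\prod_i(A-c_i\ell^k)=0$ have multiplicity $m$. Its cyclic covering of degree $d=km$ dominates the curve $y^d=\prod_i(x-c_i)$ equivariantly. The $\zeta$-eigenspace in the first cohomology of the latter curve has dimension $m^*$. Hence $s(\zeta)\geq m^*$.

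From now on $\bar H$ is algebraic and $s=s(\zeta)=r(\zeta)>m^*$. Choose $\theta$ as in Corollary \ref{choice}. Then $h$ is positive definite, so $V$ consists of holomorphic $1$-forms on $\overline X_d$. Put $\varepsilon=2/3$ if $n=6$ and $\varepsilon=1/2$ otherwise. We write $x_+$ for $\max(x,0)$.

\begin{lem}\label{gauss}
We have $\theta=\theta_n<1/2$ and $\sum_q(\rho_q-2)_+^2\leq\varepsilon^2d^2$.
\end{lem}

\begin{proof}
Suppose that $\alpha\wedge\beta=0$ for all $\alpha,\beta\in V$. Then $B(\alpha,\alpha)\cdot B(\beta,\beta)=0$, that is, $h(\alpha)h(\beta)=\sum g_q(\alpha)g_q(\beta)$. Together with (\ref{two}) this gives, for non-zero $\alpha$ and $\beta$,
$$\sum_q\Big(\frac{g_q(\alpha)}{h(\alpha)}-\frac{g_q(\beta)}{h(\beta)}\Big)^2=0 .$$
So all $g_q$ are multiples of $h$, contrary to Lemma \ref{propor}. Therefore $\alpha\wedge\beta\neq0$ for some $\alpha,\beta\in V$.

Let $\Phi=0$ be the equation of $\bar H$. Near a smooth point of $\bar H$, each form in $V$ is the differential of $\Phi^\theta u$ for a holomorphic function $u$ on $\CP^2$. Hence $\Phi^{1-2\theta}\alpha\wedge\beta$ is a holomorphic section of $K_{\CP^2}((1-2\theta)d)$. In other words, it is a form of degree $(1-2\theta)d-3$. Thus $\theta<1/2$, so that $\theta=\theta_n$ and $1-2\theta\leq\varepsilon$.

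At a general point of the plane, evaluation of the forms of $V$ defines a two-dimensional quotient of $V$. This gives a rational map to a Grassmannian, whose Pl\"ucker coordinates are the forms just described. Resolve it by blow-ups $Y'\to Y$. We obtain a quotient bundle $\mathcal F$ of $V\otimes\mathcal O_{Y'}$ of rank two. Write
$$\det\mathcal F=\delta L-\sum l_qE_q^*,$$
where the sum is over all centres of $Y'\to\CP^2$. This class is nef and $\delta\leq\varepsilon d$. Hence $\sum l_q^2\leq\varepsilon^2d^2$.

It remains to show that $\rho_q\leq l_q+2$. Let $Z\subset Y'$ be the support of $E_q^*$. It is a tree of smooth rational curves, and $\mathcal F$ is globally generated. So $H^1(Z,\mathcal F)=0$, and
$$\dim H^0(Z,\mathcal F)=2+Z\cdot\det\mathcal F\leq2+l_q .$$

Take a smooth model $X'$ of $X$ lying over $Y'$. The evaluation map $V\otimes\mathcal O_{X'}\to\Omega^1_{X'}$ factors through the pull-back of $\mathcal F$, since it does so generically. If $\alpha$ lies in the kernel of $V\to H^0(Z,\mathcal F)$, then $\alpha$ vanishes at every point over $Z$. Hence $\alpha$ lies in the radical of $B\cdot E_j$ for all $j\geq q$, and so in the radical of $g_q$. Thus $\operatorname{rank}g_q\leq l_q+2$.
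\end{proof}

\begin{lem}\label{langer}
For every integer $M\geq m$,
$$\sum_p\Big(P(p)-\frac{m_p^2}{4M}\Big)\leq\Big(1-\frac1{3M}\Big)d^2 .$$
\end{lem}

\begin{proof}
If $d<3M$, this follows from Proposition \ref{upper}. If $d\geq3M$, put $a=1/M$. The pair $(\CP^2,a\bar H)$ is log canonical, and $K_{\CP^2}+a\bar H$ is $\mathbb Q$-effective. By \cite[(11.1.1) and (0.2.3)]{La}, the local orbifold Euler numbers $e_{\rm orb}(p)$ of this pair satisfy
$$\sum_p3\big(a(\mu_p-1)+1-e_{\rm orb}(p)\big)\leq(3a-a^2)d^2-3ad$$
and $e_{\rm orb}(p)\leq(1-am_p/2)^2$. Substitute the second inequality into the first and divide by $3a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $M=m+C_0$, where $C_0\geq1350$ is an absolute integer constant chosen below. Put
$$\lambda=\frac1M\Big(\frac3{2\varepsilon}-1\Big),\qquad\tau=\frac1{2\varepsilon^3M}.$$
Then $\lambda\geq\frac5{4M}$ and $2\lambda/\theta^2\leq90/M$. We claim that for each point $q$ which is not in a special pair,
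\begin{equation}\label{point}
\frac{2\lambda}{\theta^2}D_q+\chi_q\leq G_q+\lambda w_q+\tau(\rho_q-2)_+^2 .
\end{equation}
Here $\chi_q=\frac{m_q}{4M}$ if $e_q=0$, and $\chi_q=0$ otherwise.

Suppose first that $m_q\leq M/30$. Then $\theta(1-\theta)m_q+3\leq M/90$. So the first term on the left is at most $G_q$, by Lemma \ref{gain}. Also $\chi_q\leq\lambda w_q$, and (\ref{point}) follows.

Now suppose that $m_q>M/30$, and put $z=(\rho_q+1)/m_q$. By Lemma \ref{rank}($i$), $z\leq1-\theta+3/m_q\leq9/10$. In what follows, $O(1)$ denotes a quantity bounded by an absolute constant which does not depend on $C_0$.

Since $k_q\leq\theta m_q+2$ and $m_q\leq M$, the left side of (\ref{point}) is at most $2\lambda m_q^2+O(1)$. The right side is at least
$$m_q(z^{-1}-1)+\lambda m_q^2+\tau z^2m_q^2-O(1).$$
The inequality of the arithmetic and geometric means gives $z^{-1}+z^2/(2\varepsilon^3)\geq3/(2\varepsilon)$. Therefore
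$$m_q(z^{-1}-1)+\tau z^2m_q^2\geq\lambda m_q^2+\frac{m_q(M-m_q)}M(z^{-1}-1)\geq\lambda m_q^2+\frac{C_0}{270}.$$
So (\ref{point}) holds once $C_0$ is large enough.

By Lemma \ref{gain}, the sum of (\ref{point}) over a special pair also holds. Sum (\ref{point}) over all $q\geq p$ and apply Lemma \ref{defect}. We obtain
\begin{equation}\label{sum}
\Lambda(p)\leq bP(p)-\frac{m_p}{4M}+\frac{2\lambda}{\theta^2}S(p)+\tau\sum_{q\geq p}(\rho_q-2)_+^2,
\end{equation}
where $b=1+\lambda-(1+2\theta)\lambda/\theta^2$. Note that $\frac12\leq b\leq1-\frac1{4M}$.

Since $m_p^2\leq P(p)+m_p$, Lemma \ref{langer} gives
$$\Big(1-\frac1{4M}\Big)\sum_pP(p)\leq\Big(1-\frac1{3M}\Big)d^2+\sum_p\frac{m_p}{4M}.$$
Multiplying by $b/(1-\frac1{4M})\leq1$, we get
$$\sum_p\Big(bP(p)-\frac{m_p}{4M}\Big)\leq b\Big(1-\frac1{12M}\Big)d^2 .$$
Now sum (\ref{sum}) over $p$, and use this inequality, Propositions \ref{upper} and \ref{welch}, and Lemma \ref{gauss}. The result is
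\begin{align*}
\frac s{s+1}&\leq b-\frac b{12M}+\frac{2\lambda}{\theta^2}\Big(\frac12+\theta-\theta^2\Big)+\tau\varepsilon^2\\
&=1-\lambda+\tau\varepsilon^2-\frac b{12M}\leq1-\frac1M\Big(\frac1\varepsilon-1+\frac1{24}\Big).
\end{align*}

If $n\neq6$, this says that $s+1\leq\frac{24}{25}(m+C_0)$. Since $s>m^*$, we have $m\leq s+1$, and therefore $s<24C_0$.

If $n=6$, it says that $s+1\leq\frac{24}{13}(m+C_0)$. So $s>2m$ implies $s<24C_0$.

Thus the theorem holds with $C=24C_0$.
\end{proof}

\begin{que}
Is $s(\zeta)$ bounded in terms of $m$ for all Hurwitz curves? Does the bound $\max(m^*,C)$ of Theorem {\rm\ref{sharp}} hold also for $n=6$? What is the largest exponent of $t^2-t+1$ for algebraic curves with only nodes and cusps? It lies between $4$ and $12$.
\end{que}

\begin{thebibliography}{XYZ}

\bibitem[ACL]{ACL} E.~Artal Bartolo, J.I.~Cogolludo-Agust\'{\i}n, A.~Libgober, {\it Albanese varieties of cyclic covers of the projective plane and orbifold pencils}, arXiv:1702.07328.

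\bibitem[AG]{AG} H.~Awada, M.~Golla, {\it Oka and Alexander polynomials of symplectic curves and divisibility relations}, arXiv:2412.15792.

\bibitem[BN]{BN} M.~Borodzik, A.~N\'emethi, {\it Spectrum of plane curves via knot theory}, J. London Math. Soc. {\bf 86} (2012), 87--110.

\bibitem[Bu]{Bu} N.~Budur, {\it On Hodge spectrum and multiplier ideals}, Math. Ann. {\bf 327} (2003), 257--270.

\bibitem[Ca]{Ca} E.~Casas-Alvero, {\it Singularities of plane curves}, Cambridge Univ. Press, 2000.

\bibitem[CDO]{CDO} D.~Cohen, A.~Dimca, P.~Orlik, {\it Nonresonance conditions for arrangements}, arXiv:math/0210409.

\bibitem[CL]{CL} J.I.~Cogolludo-Agust\'{\i}n, A.~Libgober, {\it Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves}, J. Reine Angew. Math. {\bf 697} (2014), 15--55.

\bibitem[DM]{DM} P.~Deligne, G.D.~Mostow, {\it Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES {\bf 63} (1986), 5--89.

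\bibitem[GK]{GK} G.-M.~Greuel, Vik.S.~Kulikov, {\it On symplectic coverings of the projective plane}, arXiv:math/0411253.

\bibitem[Kl]{Kl} R.~Kloosterman, {\it Cuspidal plane curves, syzygies and a bound on the MW-rank}, arXiv:1107.2043.

\bibitem[Ku]{Ku} Vik.S.~Kulikov, {\it On the Alexander polynomials of Hurwitz curves}, arXiv:math/0412479.

\bibitem[La]{La} A.~Langer, {\it Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. {\bf 86} (2003), 358--396; arXiv:math/0012180.

\bibitem[Laz]{Laz} R.~Lazarsfeld, {\it Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LLS]{LLS} J.~Li, Y.~Li, H.-Y.~Sun, {\it Symplectic isotopy of nodal plane curves and fillings of transverse links}, arXiv:2612.45384.

\bibitem[Lib]{Lib} A.~Libgober, {\it Alexander polynomial of plane algebraic curves and cyclic multiple planes}, Duke Math. J. {\bf 49} (1982), 833--851.

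\bibitem[Mo]{Mo} B.~Moishezon, {\it The arithmetic of braids and a statement of Chisini}, Contemp. Math. {\bf 164} (1994), 151--175.

\bibitem[No]{No} M.V.~Nori, {\it Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. {\bf 16} (1983), 305--344.

\bibitem[PS]{PS} S.~Papadima, A.~Suciu, {\it The Milnor fibration of a hyperplane arrangement: from modular resonance to algebraic monodromy}, Proc. London Math. Soc. {\bf 114} (2017), 961--1004.

\bibitem[Va]{Va} A.N.~Varchenko, {\it Semicontinuity of the spectrum and an upper bound for the number of singular points of a projective hypersurface}, Dokl. Akad. Nauk SSSR {\bf 270} (1983), 1294--1297.

\bibitem[Vi]{Vi} O.~Viro, {\it Twisted acyclicity of a circle and signatures of a link}, J. Knot Theory Ramifications {\bf 18} (2009), 729--755.

\bibitem[We]{We} L.R.~Welch, {\it Lower bounds on the maximum cross correlation of signals}, IEEE Trans. Inform. Theory {\bf 20} (1974), 397--399.

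\bibitem[XYZ]{XYZ} B.~Xie, C.~Yu, Z.~Zheng, {\it Monodromy eigenvalues of Milnor fibers for line arrangements}, arXiv:2609.06416.

\end{thebibliography}

\end{document}
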